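\documentclass[12pt,a4paper]{amsart}

\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools,thm-restate}

\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dv}{div}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Gd}{\mathcal{G}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\one}{\mathbf{1}}
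\newcommand{\eps}{\varepsilon}
\newcommand{\tS}{\widetilde{\Sigma}}

\begin{document}

\title{On the isometry group of finite-dimensional $RCD(K,\infty)$-spaces.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the isometries of an $RCD(K,\infty)$-space form a Lie group as soon as one subset of positive measure has finite Hausdorff dimension. No synthetic dimension bound, doubling property or local compactness is assumed, and the isometries need not preserve the measure. We also give the sharp bound for the dimension of the group and determine the spaces that attain it.
\end{abstract}
\maketitle

\section{Introduction.}

The condition $CD(K,N)$ of Sturm \cite{St} and Lott--Villani \cite{LV} uses optimal transport to express that a metric measure space has Ricci curvature at least $K$ and dimension at most $N$. Asking in addition that $W^{1,2}$ be a Hilbert space leads to the class $RCD(K,\infty)$ of Ambrosio--Gigli--Savar\'e \cite{AGS1,AGMR} and to its subclasses $RCD^*(K,N)$. A finite $N$ bounds more than the dimension. A complete weighted manifold with $\mathrm{Ric}+\Hess V\geq K$ is an $RCD(K,\infty)$-space for any potential $V$, whereas a finite $N$ also restricts $\nabla V$. The structure theory for finite $N$ \cite{MN,KM,BS} rests on the Bishop--Gromov inequality, which is lost when $N=\infty$.

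Myers and Steenrod \cite{MS} proved that the isometries of a Riemannian manifold form a Lie group. This was extended to Alexandrov spaces in \cite{FY}, to Ricci limit spaces in \cite{CC,CN}, and to $RCD^*(K,N)$-spaces with $N<\infty$ by Guijarro and Santos-Rodr\'iguez \cite{GSR} and, independently, by Sosa \cite{So}. The last two proofs blow up small subgroups at a point with a Euclidean tangent cone.

For $N=\infty$ the statement is false. The $\ell^2$-product of circles with radii $2^{-i}$, with its Haar measure, is a limit of flat tori and hence a compact $RCD(0,\infty)$-space. Its isometry group contains an infinite-dimensional torus. We will show that infinite dimension is the only obstruction.

Call $(X,d,\m)$ \emph{finite-dimensional} if some Borel set of positive measure has finite Hausdorff dimension. The infimum $n$ of the Hausdorff dimensions of such sets is the \emph{dimension} of $X$; it turns out to be an integer. We give the group $\Iso(X)$ of all isometries of $(X,d)$ the compact-open topology.

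\begin{restatable}{mainthm}{liegroup}\label{thm:lie}
Let $(X,d,\m)$ be a finite-dimensional $RCD(K,\infty)$-space. Then $\Iso(X)$ is a Lie group.
\end{restatable}

The space is not assumed to be locally compact, so even the local compactness of $\Iso(X)$ is part of the conclusion. The classical dimension bound also holds.

\begin{restatable}{mainthm}{dimensionbound}\label{thm:dim}
If $(X,d,\m)$ is an $RCD(K,\infty)$-space of dimension $n<\infty$, then $\dim\Iso(X)\leq n(n+1)/2$.
\end{restatable}

Equality occurs only for the model spaces.

\begin{restatable}{mainthm}{maximal}\label{thm:rig}
If $(X,d,\m)$ is an $RCD(K,\infty)$-space of dimension $n<\infty$ and $\dim\Iso(X)=n(n+1)/2$, then, after scaling, $X$ is isometric to $\R^n$, $\mathbb{S}^n$, $\R P^n$ or $\mathbb{H}^n$.
\end{restatable}

An $RCD^*(K,N)$-space is an $RCD(K,\infty)$-space of dimension $n\leq\lfloor N\rfloor$, so these statements contain the three theorems of \cite{GSR}. For finite $N$, bounds in terms of the essential dimension were studied in \cite{GKMS,SR,NSZ}. Sosa's criterion \cite{So} applies beyond $RCD^*(K,N)$-spaces, but it requires local compactness and well-behaved Gromov--Hausdorff tangent cones, and we have neither. Our results apply, for instance, to all measured limits of weighted $n$-manifolds with $\mathrm{Ric}+\Hess V\geq K$, with no bound on $V$ or $\nabla V$ (Remark \ref{rem:limits}).

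The proof uses the heat kernel in place of tangent cones. The first difficulty is that an isometry might carry $\m$ to a singular measure. For finite $N$ this is excluded by Kell's measure rigidity theorem \cite{Ke}, which needs a contraction estimate that is not at our disposal. We prove instead that the $\m$-null sets are exactly the purely $n$-unrectifiable sets. On the way we need, and prove, versions for $N=\infty$ of the rectifiability theorem of Mondino--Naber \cite{MN} and of the constancy of dimension of Bru\`e--Semola \cite{BS}. As in \cite{BS}, constancy comes from flows of Sobolev vector fields, here through a commutator estimate modelled on \cite{AT}. We also use Krylov's occupation estimate \cite{Kr}. The local compactness of $\Iso(X)$ comes from a variant of the entropy argument of Rajala--Sturm \cite{RS}.

Section 2 collects background. In Section 3 we study charts by means of the heat kernel, and in Section 4 we describe the null sets. Theorems \ref{thm:lie}, \ref{thm:dim} and \ref{thm:rig} are proved in Sections 5, 6 and 7 respectively.

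\section{Preliminaries.}

Throughout, $(X,d,\m)$ is an $RCD(K,\infty)$-space. Thus $X$ is complete and separable, $\m$ has full support and is finite on bounded sets, $CD(K,\infty)$ holds, and $W^{1,2}$ is a Hilbert space. Then $X$ is a length space. We may assume that $K\leq0$ and that $X$ is not a point. Unless another source is given, the facts below are from \cite{AGS1,AGMR,AGS2,Sa,Gi}. We write $|E|$ for the Lebesgue measure of $E\subset\R^k$, and we use the operator norm for matrices.

\subsection{Sobolev functions}
We write $\Gamma(f,g)=\langle\nabla f,\nabla g\rangle$ and $\Gamma(f)=|\nabla f|^2$. Gradients are local, so they are defined for all Lipschitz functions. They satisfy $|\nabla f|\leq\lip f$, where $\lip f(x)=\lim_{r\to0}\Lip(f|_{B(x,r)})$. Conversely, if $f$ is Lipschitz and $\zeta$ is continuous, then
\begin{equation}\label{eq:stl}
|\nabla f|\leq\zeta\ \text{ a.e.}\quad\Longrightarrow\quad\lip f\leq\zeta\ \text{ everywhere.}
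\end{equation}
If uniformly Lipschitz functions $f_j$ converge to $f$ pointwise on a bounded Borel set $A$, then weak compactness and locality give
\begin{equation}\label{eq:weak}
\nabla f_j\rightharpoonup\nabla f\quad\text{weakly in }L^2\text{ on }A.
\end{equation}

\subsection{The heat flow}
For \emph{every} $x\in X$ and $t>0$ there is a probability measure $\nu_t^x\ll\m$ such that $P_tf(x)=\int f\,d\nu_t^x$ represents $e^{t\Delta}f$. The semigroup law holds at every point, and $\nu_t^x\to\delta_x$ as $t\to0$. Moreover $\Lip P_tf\leq e^{-Kt}\Lip f$ and $|\nabla P_tf|\leq e^{-Kt}P_t|\nabla f|$.

Put $a_t=2\int_0^te^{2Ks}ds$ and $b_t=2\int_0^te^{-2Ks}ds$. For bounded Borel $f$,
\begin{equation}\label{eq:rev}
a_t\,\Gamma(P_tf)(y)\leq\Var_{\nu_t^y}(f)\ \text{ for a.e. }y,\qquad\Lip P_tf\leq a_t^{-1/2}\|f\|_\infty.
\end{equation}
If $f$ is also Lipschitz or in $W^{1,2}$, then
\begin{equation}\label{eq:poin}
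\Var_{\nu_t^x}(f)\leq b_t\,P_t\Gamma(f)(x)\quad\text{for every }x.
\end{equation}
To pass from almost every $x$ to every $x$, integrate the inequality for the time $t-r$ against $\nu_r^x$ and let $r\to0$. For bounded $f\geq1$ we have the log-Harnack inequality
\begin{equation}\label{eq:harnack}
P_t(\log f)(x)\leq\log P_tf(y)+\frac{d(x,y)^2}{2a_t}.
\end{equation}
Finally, Stein's maximal theorem \cite{Ste} implies that for bounded Borel $f$
\begin{equation}\label{eq:stein}
P_t|f-f(y)|(y)\to0\quad\text{as }t\to0,\text{ for a.e. }y.
\end{equation}

\subsection{Second order calculus}
Let $\T$ be the space of all $f\in D(\Delta)$ such that $f$ and $\Delta f$ are bounded, Lipschitz and in $W^{1,2}$. If $g$ is Lipschitz with bounded support, then $M_tg=\frac1t\int_0^tP_sg\,ds$ lies in $\T$ and $\Delta M_tg=(P_tg-g)/t$. As $t\to0$, $M_tg\to g$ pointwise and in $W^{1,2}$. In particular $\T$ is dense in $W^{1,2}$.

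For $f,g\in\T$ we have $\Hess f\in L^2$, $\Gamma(f,g)\in W^{1,2}$, and
\begin{equation}\label{eq:hess}
d\Gamma(f,g)=\Hess f(\nabla g,\cdot)+\Hess g(\nabla f,\cdot).
\end{equation}
The Bochner inequality $\frac12\Delta\Gamma(f)\geq|\Hess f|^2+\Gamma(f,\Delta f)+K\Gamma(f)$ holds weakly. Integrating it along the heat flow gives, for $0<r<t$,
\begin{gather}
P_r\Gamma(f)+2\int_r^tP_s\big(|\Hess f|^2+\Gamma(f,\Delta f)+K\Gamma(f)\big)\,ds\leq P_t\Gamma(f),\label{eq:boch1}\\
2\int_0^tP_s|\Hess P_{t-s}f|^2\,ds\leq e^{-2Kt}P_t\Gamma(f).\label{eq:boch2}
\end{gather}
These hold at every point $x$, as one sees by integrating the a.e.\ inequalities against $\nu_r^x$.

For $\varphi=(\varphi^1,\dots,\varphi^k)\in\T^k$, let $\Sigma=(\Gamma(\varphi^i,\varphi^j))$ be its \emph{Gram matrix}. Let $R_{\geq k}$ be the essential union of the sets $\{\det\Sigma>0\}$ over all $\varphi\in\T^k$. Put $R_{\geq0}=X$, $R_{>k}=R_{\geq k+1}$ and $R_k=R_{\geq k}\setminus R_{>k}$. On $R_k$, any $k$ independent gradients span all other gradients.

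\subsection{Optimal transport and flows}
Two probability measures of finite entropy with bounded supports are joined by an optimal geodesic plan, and $\Ent=\Ent_\m$ is $K$-convex along every such plan. We use the following theorem of Rajala and Sturm.

\begin{thm}[{\cite[Corollary 1.4]{RS}}]\label{thm:RS}
An optimal geodesic plan between two absolutely continuous measures with finite second moments is unique and is induced by a map.
\end{thm}

For $f\in\T$, the field $\nabla f$ has a regular Lagrangian flow $(\Fl_\tau)_{\tau\in\R}$, by \cite{AT}. It satisfies $\Fl_\tau\circ\Fl_\sigma=\Fl_{\tau+\sigma}$ a.e., and $e^{-C|\tau|}\m\leq(\Fl_\tau)_\#\m\leq e^{C|\tau|}\m$. For $v\in W^{1,2}$, the curve $\tau\mapsto v\circ\Fl_\tau$ is $C^1$ in $L^2$, with derivative $\Gamma(f,v)\circ\Fl_\tau$.

\subsection{Topological groups}
On $\Iso(X)$ the compact-open topology is that of pointwise convergence, and it is separable and metrizable.

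\begin{thm}[Gleason--Yamabe, see \cite{Tao}]\label{thm:GY}
Every locally compact group has an open subgroup $G'$ with the following property: each neighbourhood of the identity contains a compact normal subgroup $H$ of $G'$ such that $G'/H$ is a Lie group.
\end{thm}

\section{Charts and the heat kernel.}

In this section $n\geq1$ is any integer, and $C$ denotes constants that depend only on $n$.

Let $\varphi\in\T^n$. By \eqref{eq:boch1}, for each $\xi\in\R^n$ the function $s\mapsto P_s\Gamma(\xi\cdot\varphi)(x)$ becomes nondecreasing after adding a fixed multiple of $s$. Hence
\[
\tS(x)=\lim_{s\to0}P_s\Sigma(x)
\]
exists at every point. It equals $\Sigma$ a.e., and $\tS\xi\cdot\xi$ is upper semicontinuous. Applying \eqref{eq:stl} to the continuous majorants given by this monotonicity, we get
\begin{equation}\label{eq:slope}
\lip(\xi\cdot\varphi)(x)^2\leq\tS(x)\xi\cdot\xi\quad\text{for every }x\in X.
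\end{equation}

\begin{defi}
A \emph{chart} is a map $\varphi\in\T^n$ with $1$-Lipschitz components. Its \emph{good set} is the closed set
\[
\Gd_\eps(\varphi)=\big\{x:\ \tS(x)\geq(\tfrac1n-\eps)\Id\ \text{ and }\ \tS^{ii}(x)\geq1-\eps\text{ for all }i\big\}.
\]
A point $x\in\Gd_\eps(\varphi)$ is an \emph{$\eps$-point} of $\varphi$ if moreover
\[
K\geq-\eps,\qquad\|\Delta\varphi^i\|_\infty+\Lip\Delta\varphi^i\leq\eps\ \text{ for all }i,\qquad\nu_s^x(R_{>n})\leq\eps\ \text{ for }0<s\leq1.
\]
\end{defi}

Replacing $(d,\varphi)$ by $(\lambda d,\lambda\varphi)$ does not change $\Sigma$ or $\Gd_\eps(\varphi)$. Therefore, if $x\in\Gd_\eps(\varphi)$ and $\nu_s^x(R_{>n})\leq\eps$ for $s\leq t_0$, then $x$ is an $\eps$-point after this rescaling, for all $\lambda\geq\lambda_0(K,\varphi,t_0,\eps)$.

The first lemma is our substitute for the dimension term in the Bochner inequality.

\begin{lem}\label{lem:trace}
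Let $\varphi$ be a chart and $u\in\T$. Almost everywhere on $\{\Sigma\geq\frac1{4n}\Id\}\setminus R_{>n}$,
\[
|\Delta u|\leq C\big(|\Hess u|+(|\Hess\varphi|+|\Delta\varphi|)\,|\nabla u|\big).
\]
Moreover $\Delta u=0$ a.e.\ on $R_0$.
\end{lem}

\begin{proof}
Let $Y=\nabla u-\sum_ic_i\nabla\varphi^i$ with $c_i\in W^{1,2}\cap L^\infty$, so that
\[
\dv Y=\Delta u-\sum_i\big(\Gamma(c_i,\varphi^i)+c_i\Delta\varphi^i\big).
\]
We claim that $\dv Y=0$ a.e.\ on $\{Y=0\}$. By \eqref{eq:hess}, the function $h=|Y|^2$ is in $W^{1,2}$, and $|\nabla h|\leq\Lambda|Y|$ for some $\Lambda\in L^2$. Let $\zeta$ be Lipschitz with bounded support, and let $\beta_\delta=(1-h/\delta)_+$. Then
\[
\Big|\int\zeta\beta_\delta\dv Y\,d\m\Big|\leq\sqrt\delta\int|\nabla\zeta|\,d\m+\int_{\{0<h<\delta\}}|\zeta|\Lambda\,d\m.
\]
Letting $\delta\to0$ proves the claim. The choice $c_i=0$ gives the assertion about $R_0$.

Now take $c=\Theta(\Sigma)\Gamma(u,\varphi)$, where $\Theta$ is smooth with compact support and $\Theta(\Sigma)=\Sigma^{-1}$ when $\frac1{4n}\Id\leq\Sigma\leq n\Id$. Then $Y=0$ on the set in the statement. We have $|c|\leq C|\nabla u|$, and \eqref{eq:hess} gives $|\nabla c|\leq C(|\Hess u|+|\Hess\varphi||\nabla u|)$. The inequality follows from the claim.
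\end{proof}

\begin{lem}\label{lem:goodpoint}
Let $x$ be an $\eps$-point of a chart $\varphi$, with $\eps$ small in terms of $n$, and put $A=\tS(x)$. For $0<t\leq1$,
\begin{gather}
\int_0^1P_s|\Hess\varphi|^2(x)\,ds\leq C\eps,\qquad\frac1t\int_0^tP_s|\Sigma-A|^2(x)\,ds\leq C\eps,\label{eq:conc}\\
\int d(x,\cdot)\,d\nu_t^x\leq C\sqrt t.\label{eq:moment}
\end{gather}
\end{lem}

\begin{proof}
Apply \eqref{eq:boch1} to $\varphi^i$ and let $r\to0$. Since $A^{ii}\geq1-\eps$ and $\Sigma^{ii}\leq1$, this gives the first bound in \eqref{eq:conc}. Applied to $\xi\cdot\varphi$, the same inequality shows that $P_s\Sigma(x)-A+C\eps\Id$ is positive semidefinite for $s\leq1$. Its diagonal entries are at most $C\eps$, so $|P_s\Sigma(x)-A|\leq C\eps$. By \eqref{eq:poin} and \eqref{eq:hess}, each entry of $\Sigma$ has variance at most $CsP_s|\Hess\varphi|^2(x)$ under $\nu_s^x$. The second bound follows.

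Next, let $f$ be $1$-Lipschitz with bounded support, and put $v_s=P_{t-s}(tM_tf)$ for $0<s<t$. Then $v_s$ is $Ct$-Lipschitz. The function $\Delta v_s=P_{t-s}(P_tf-f)$ is $C$-Lipschitz, and its mean under $\nu_s^x$ is
\[
\kappa=P_{2t}f(x)-P_tf(x).
\]
By \eqref{eq:boch2} and \eqref{eq:conc}, there is $s\in(0,t)$ with
\[
P_s|\Hess v_s|^2(x)\leq Ct,\qquad P_s|\Hess\varphi|^2(x)\leq C/t,\qquad P_s|\Sigma-A|^2(x)\leq C\eps.
\]
By Chebyshev's inequality and \eqref{eq:poin}, there is a subset of $X\setminus R_{>n}$ of positive measure on which
\[
\Sigma\geq\tfrac1{4n}\Id,\qquad|\Hess v_s|\leq C\sqrt t,\qquad|\Hess\varphi|\leq C/\sqrt t,\qquad|\Delta v_s-\kappa|\leq C\sqrt t.
\]
Lemma \ref{lem:trace} now gives $|\kappa|\leq C\sqrt t$. Summing over the times $2^{-k}t$, we get $|P_tf(x)-f(x)|\leq C\sqrt t$. To obtain \eqref{eq:moment}, take $f=(\rho-d(x,\cdot))_+$ and let $\rho\to\infty$.
\end{proof}

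The next proposition is the main estimate. It holds at all $\eps$-points and not only at almost all of them, which is what will let us treat isometries that do not preserve $\m$.

\begin{prop}\label{prop:key}
There are $D=D(n)$ and $\eps_n\in(0,\frac1{2n})$ with the following property. If $x,x'$ are $\eps_n$-points of a chart $\varphi$ and $d(x,x')=D$, then $|\varphi(x)-\varphi(x')|>1$.
\end{prop}

\begin{proof}
Suppose that $|\varphi(x)-\varphi(x')|\leq1$. Put $w=\varphi-\varphi(x)$, $A=\tS(x)$ and $A'=\tS(x')$. The number $\eps=\eps_n$ will be fixed last. We reweight the heat kernel by a Gaussian factor that cancels its dependence on $\varphi$. This produces a function that separates $x$ from $x'$ and yet has almost no gradient.

\emph{Step 1: the function.} By \eqref{eq:moment} there is $L=L(n)$ with $\nu_1^x(|w|>L)\leq0.1$. Let $\chi:\R^n\to[0,1]$ be continuous, equal to $1$ on $\{|\zeta|\leq L\}$ and to $0$ on $\{|\zeta|\geq2L\}$. With $f=\one_{B(x,D/2)}$, define
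\begin{gather*}
k(\xi,\zeta)=\chi(\zeta)\exp\big(\tfrac14A^{-1}\xi\cdot\xi-\tfrac12A^{-1}\xi\cdot\zeta\big),\\
F(y)=\int f(z)\,k(w(y),w(z))\,d\nu_1^y(z).
\end{gather*}
Write $C_M$ for constants that depend only on $n$ and $M$. By \eqref{eq:rev}, $F$ is bounded by $C_M$ and $C_M$-Lipschitz on $\{|w|\leq M\}$.

By \eqref{eq:moment} we have $F(x)\geq0.9-C/D$ and $F(x')\leq C/D$. Fix $D$ so that $F(x)\geq0.8$ and $F(x')\leq0.1$. Then fix $r_0=r_0(n)\leq1$ so that
\begin{equation}\label{eq:sep}
F\geq0.7\ \text{ on }B(x,r_0),\qquad F\leq0.2\ \text{ on }B(x',r_0).
\end{equation}

\emph{Step 2: two overlapping kernels.} By \eqref{eq:moment} there is $\sigma=\sigma(n)\leq1$ such that $\nu_s^x(B(x,r_0))$ and $\nu_s^{x'}(B(x',r_0))$ exceed $\frac12$ for $s\leq\sigma$. There is also $\eta=\eta(n)\in(0,\frac12)$ such that, for $s\in[\sigma/2,\sigma]$,
\begin{equation}\label{eq:overlap}
\nu_s^x(E)\geq1-\eta\ \text{ and }\ \nu_s^{x'}(E')\geq1-\eta\quad\Longrightarrow\quad E\cap E'\neq\emptyset.
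\end{equation}
Indeed, if $E\cap E'=\emptyset$, then \eqref{eq:harnack} for the function $1+\eta^{-1}\one_E$ gives
\[
(1-\eta)\log(1/\eta)\leq\log2+D^2/(2a_s),
\]
which is false for small $\eta$.

By \eqref{eq:conc} we can fix $s\in[\sigma/2,\sigma]$ with $P_s|\Sigma-A|^2(x)+P_s|\Sigma-A'|^2(x')\leq C\eps$. Put $\delta=\eps^{1/4}$. For small $\eps$, Chebyshev's inequality and \eqref{eq:overlap} give $|A-A'|\leq2\delta$. Hence the set
\[
\Omega=\{|\Sigma-A|\leq3\delta\}\setminus R_{>n}
\]
has measure at least $1-C\delta^2$ for both $\nu_s^x$ and $\nu_s^{x'}$.

\emph{Step 3: the gradient of $F$.} By \eqref{eq:rev}, for a.e.\ $y$ the quadratic form
\[
Q_y(u)=\Var_{\nu_1^y}(u)-a_1\Gamma(P_1u)(y)
\]
is nonnegative on the span of any given finite family of bounded functions. The numbers $a_1$ and $b_1$ are within $C\eps$ of $2$. The function $P_1\varphi^i-\varphi^i=\int_0^1P_r\Delta\varphi^i\,dr$ and its gradient are bounded by $C\eps$. On $\Omega$ we have $\Sigma^{ii}\geq1-4\delta$, so \eqref{eq:poin} gives $Q_y(\varphi^i)\leq C\delta$ there. The Cauchy--Schwarz inequality for $Q_y$ now yields, for bounded Borel $u$ and a.e.\ $y\in\Omega$,
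\begin{equation}\label{eq:score}
\Gamma(P_1u,\varphi^i)(y)=\frac12\int u(z)\big(w^i(z)-w^i(y)\big)\,d\nu_1^y(z)+O\big(\sqrt\delta\,\|u\|_\infty\big).
\end{equation}

Expand $k(\xi,\zeta)=\sum_\alpha\xi^\alpha k_\alpha(\zeta)$, where $\sum_\alpha M^{|\alpha|}\|k_\alpha\|_\infty\leq C_M$ for every $M$. Then $F=\sum_\alpha w^\alpha P_1(fk_\alpha(w))$, and we may differentiate and apply \eqref{eq:score} term by term. Note that $\nabla_\xi k=\frac12kA^{-1}(\xi-\zeta)$. For a.e.\ $y\in\Omega\cap\{|w|\leq M\}$ we obtain
\[
\Gamma(F,\varphi)(y)=\frac12\big(\Id-\Sigma(y)A^{-1}\big)\int f(z)\,k(w(y),w(z))\big(w(z)-w(y)\big)\,d\nu_1^y(z)+O(C_M\sqrt\delta).
\]
The first term is at most $C_M\delta$. On $\Omega$ the gradients $\nabla\varphi^i$ span all gradients, and $\Sigma\geq\frac1{4n}\Id$. Therefore
\[
|\nabla F|\leq C_M\sqrt\delta\quad\text{a.e.\ on }\Omega\cap\{|w|\leq M\}.
\]

\emph{Step 4: conclusion.} Let $M\geq1+\sqrt n$, and let $\theta(r)=\min\{1,(2-r)_+\}$. The function $F_M=\theta(|w|/M)\min\{F,1\}$ is bounded and Lipschitz, and it still satisfies \eqref{eq:sep}. Moreover
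\[
|\nabla F_M|\leq C/M+C_M\big(\sqrt\delta+\one_{X\setminus\Omega}\big).
\]
By \eqref{eq:poin}, its variances under $\nu_s^x$ and $\nu_s^{x'}$ are at most $C/M^2+C_M\delta$.

Let $e$ and $e'$ be the corresponding means. Choose $M$ large and then $\eps$ small, so that
\[
\nu_s^x(|F_M-e|\leq0.1)\geq1-\eta,\qquad\nu_s^{x'}(|F_M-e'|\leq0.1)\geq1-\eta.
\]
The first set meets $B(x,r_0)$, so $e\geq0.6$. The second meets $B(x',r_0)$, so $e'\leq0.3$. But the two sets intersect by \eqref{eq:overlap}, so $|e-e'|\leq0.2$. This is a contradiction.
\end{proof}

Rescaling by $\lambda=D/d(x,x')$ gives the following.

\begin{cor}\label{cor:bilip}
For every chart $\varphi$ and $t_0>0$ there is $r>0$ with the following property. Suppose that $x,x'\in\Gd_{\eps_n}(\varphi)$, that $d(x,x')\leq r$, and that $\nu_s^x(R_{>n})$ and $\nu_s^{x'}(R_{>n})$ are at most $\eps_n$ for $s\leq t_0$. Then
\[
d(x,x')\leq D\,|\varphi(x)-\varphi(x')|.
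\]
\end{cor}

We close the section with a form of Krylov's estimate \cite{Kr}.

\begin{lem}\label{lem:krylov}
Let $\varphi$ be a chart, and suppose that $K\geq-1$ and $|\Delta\varphi^i|\leq1$. For every $x\in X$ and every Borel set $E\subset\R^n$,
\[
\int_0^1P_s\big(\one_E(\varphi)(\det\Sigma)^{1/n}\big)(x)\,ds\leq C|E|^{1/n}.
\]
Consequently, for every $\varphi\in\T^n$, the image under $\varphi$ of $\m|_{\{\det\Sigma>0\}}$ is absolutely continuous.
\end{lem}

\begin{proof}
We may assume that $E$ is compact. Let $U\supset E$ be open and bounded. Take the Brenier map from $U$ to the ball of volume $|U|$ centred at $0$. Its potential extends to a convex function on $\R^n$ with Lipschitz constant $\ell\leq C|U|^{1/n}$. The absolutely continuous part of its Hessian has determinant $1$ a.e.\ on $U$, by \cite{Mc}. Since $\det^{1/n}$ is concave and monotone on nonnegative matrices, a small mollification $F$ is smooth, convex and $\ell$-Lipschitz, and $\det D^2F\geq1$ on $E$. Hence
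\[
\Delta(F\circ\varphi)=\operatorname{tr}\big(D^2F(\varphi)\Sigma\big)+\nabla F(\varphi)\cdot\Delta\varphi\geq n\one_E(\varphi)(\det\Sigma)^{1/n}-C\ell.
\]
On the other hand, by \eqref{eq:poin},
\[
\int_0^1P_s\Delta(F\circ\varphi)(x)\,ds=P_1(F\circ\varphi)(x)-F(\varphi(x))\leq\ell\,P_1|\varphi-\varphi(x)|(x)\leq C\ell.
\]
Letting $U$ decrease to $E$ proves the inequality. For the last assertion, scale $d$ and $\varphi$, take $|E|=0$, and integrate in $x$.
\end{proof}

\section{Null sets of a finite-dimensional $RCD(K,\infty)$-space.}

By Lemma \ref{lem:krylov}, a subset of $R_{\geq k}$ of positive measure has Hausdorff dimension at least $k$. So if $X$ is finite-dimensional, then $\m(R_j)>0$ for some finite $j$. From now on we assume this, and we let $n$ be the least such $j$. Theorem \ref{thm:structure} will show that $n$ is the dimension defined in the introduction.

\begin{lem}\label{lem:irreducible}
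Let $E$ be a Borel set of positive measure. Suppose that $\int_E\Delta M_tg\,d\m=0$ for all $t>0$ and all Lipschitz $g$ with bounded support. Then $E$ has full measure.
\end{lem}

\begin{proof}
The hypothesis says that $P_t\one_E=\one_E$ a.e. Thus the continuous function $P_t\one_E$ takes only the values $0$ and $1$, and $X$ is connected.
\end{proof}

In particular $n\geq1$. Otherwise $R_0$ would have full measure by Lemmas \ref{lem:trace} and \ref{lem:irreducible}, and $X$ would be a point by \eqref{eq:stl}.

\begin{lem}\label{lem:charts}
Let $k\geq1$ and $\eps>0$. Up to a null set, every Borel subset of $R_{\geq k}$ is a countable disjoint union of compact sets, on each of which some chart with $k$ components satisfies $|\tS-\Id|\leq\eps$.
\end{lem}

\begin{proof}
By exhaustion, it suffices to find one such compact set of positive measure inside a given set $A\subset R_{\geq k}$ of positive measure. Let $\eps'\ll\eps$. Taking linear combinations with constant coefficients, we find $u\in\T^k$ with $|\tS_u-\Id|\leq\eps'$ on a set $A'\subset A$ of positive measure. Choose $x\in A'$ in the support of $\m|_{A'}$. By \eqref{eq:slope}, each $u^i/(1+2\eps')$ is $1$-Lipschitz on a ball around $x$. Extend it to a $1$-Lipschitz function $f^i$ with bounded support. The charts $e^{Kt}M_tf$ converge to $f$ in $W^{1,2}$, so one of them has the required property on a subset of $A'$ of positive measure.
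\end{proof}

\begin{defi}
An \emph{$\eps$-patch} is a compact set $Z$ with a chart $\varphi\in\T^n$ such that $|\tS-\Id|\leq\eps$ on $Z$, and $d(x,x')\leq D|\varphi(x)-\varphi(x')|$ for all $x,x'\in Z$.
\end{defi}

By \eqref{eq:stein}, $\nu_s^x(R_{>n})\to0$ as $s\to0$ for a.e.\ $x\in R_n$. Hence Lemma \ref{lem:charts} and Corollary \ref{cor:bilip} give the following.

\begin{prop}\label{prop:patches}
For every $\eps>0$, every Borel subset of $R_n$ is, up to a null set, a countable disjoint union of $\eps$-patches.
\end{prop}

Our next goal is to show that $R_n$ has full measure. This takes two lemmas.

\begin{lem}\label{lem:clt}
Let $\varphi\in\T^k$. For a.e.\ $y$, the law of $(\varphi-\varphi(y))/\sqrt t$ under $\nu_t^y$ converges as $t\to0$ to the centred Gaussian with covariance $2\Sigma(y)$.
\end{lem}

\begin{proof}
Take $y$ such that \eqref{eq:stein} holds for the entries of $\Sigma$. Put $h(s)=P_s\big(e^{i\xi\cdot(\varphi-\varphi(y))/\sqrt t}\big)(y)$. By the chain rule, $t\,h'(s)=-(\Sigma(y)\xi\cdot\xi)\,h(s)+o(1)$ as $t\to0$, uniformly for $s\leq t$. Hence $h(t)\to e^{-\Sigma(y)\xi\cdot\xi}$.
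\end{proof}

\begin{lem}\label{lem:commutator}
Let $f\in\T$, let $\Fl_\tau$ be the flow of $\nabla f$, and let $u$ be a bounded Borel function. If $v\in W^{1,2}$, and either $u\in L^2$ or $v$ has bounded support, then
\begin{equation}\label{eq:transport}
\frac{d}{d\tau}\int(u\circ\Fl_\tau)\,v\,d\m=-\int(u\circ\Fl_\tau)\dv(v\nabla f)\,d\m.
\end{equation}
Moreover there is a constant $C_f$, independent of $u$, such that for $0<s\leq1$ and $|\tau|\leq1$,
\begin{equation}\label{eq:comm}
\big\|P_s(u\circ\Fl_\tau)-(P_su)\circ\Fl_\tau\big\|_{L^2}\leq C_f|\tau|\,\|u\|_\infty.
\end{equation}
\end{lem}

\begin{proof}
Let $\rho_\tau$ be the density of $(\Fl_\tau)_\#\m$. The functions $(\rho_\tau-1)/\tau$ are uniformly bounded for small $\tau$. Testing them against Lipschitz functions with bounded support shows that they converge weakly$^*$ to $-\Delta f$. Since
\[
\int(u\circ\Fl_\tau)\,v\,d\m=\int u\,(v\circ\Fl_{-\tau})\,\rho_\tau\,d\m,
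\]
we get \eqref{eq:transport} at $\tau=0$. The group law gives it for all $\tau$.

Define a bounded operator $T_s$ on $L^2$ by
\[
\int g\,T_su\,d\m=-\int u\dv\big((P_sg)\nabla f\big)\,d\m-\int g\,\Gamma(f,P_su)\,d\m.
\]
For $u,g\in\T$ put $U=P_\sigma u$, $W=P_{s-\sigma}g$ and $h(\sigma)=\int\Gamma(f,U)W\,d\m$. Then $\int g\,T_su\,d\m=h(0)-h(s)$. Integration by parts and \eqref{eq:hess} give
\begin{align*}
h'(\sigma)&=\int\big(W\,\Gamma(f,\Delta U)-\Gamma(f,U)\,\Delta W\big)\,d\m\\
&=\int\big(2\Hess f(\nabla U,\nabla W)+W\,\Gamma(\Delta f,U)\big)\,d\m.
\end{align*}
By \eqref{eq:rev} and the bound $\|\nabla W\|_{L^2}\leq(s-\sigma)^{-1/2}\|g\|_{L^2}$, we have
\[
|h'(\sigma)|\leq C_f\,\sigma^{-1/2}(s-\sigma)^{-1/2}\,\|u\|_\infty\|g\|_{L^2}.
\]
Integrating in $\sigma$ and approximating, we get $\|T_su\|_{L^2}\leq C_f\|u\|_\infty$ for all $u\in L^2\cap L^\infty$.

For such $u$, \eqref{eq:transport} shows that the curve $\sigma\mapsto\big(P_s(u\circ\Fl_\sigma)\big)\circ\Fl_{\tau-\sigma}$ is $C^1$ in $L^2$, with derivative $\big(T_s(u\circ\Fl_\sigma)\big)\circ\Fl_{\tau-\sigma}$. This proves \eqref{eq:comm} for $u\in L^2\cap L^\infty$. The general case follows by restricting $u$ to large balls and using Fatou's lemma.
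\end{proof}

\begin{prop}\label{prop:constant}
The set $R_n$ has full measure.
\end{prop}

\begin{proof}
Let $L\geq1$ and $\delta\leq1$ be constants that will depend only on $n$. For $t>0$ put $s=\delta^2t$. For a Borel map $\psi:X\to\R^{n+1}$, define
\[
I_r^\psi(y)=\int\exp\Big(-\frac{|\psi(z)-\psi(y)|^2}{L^2s}\Big)\,d\nu_r^y(z).
\]
We will use $I_s^\psi$ and $I_{t+s}^\psi$ to tell $R_n$ from $R_{>n}$.

For a.e.\ $y\in R_n$ there is a $\frac12$-patch $(Z,\varphi)$ containing $y$ with $\nu_t^y(Z)\to1$. The ball $B(y,\sqrt s/4)$ contains $Z\cap\{|\varphi-\varphi(y)|<\sqrt s/(4D)\}$. By Lemma \ref{lem:clt}, its $\nu_t^y$-measure is at least $c\delta^n$ for small $t$, where $c=c(n)>0$. If $0\leq u\leq1$ and $s$ is small, then \eqref{eq:rev} gives $P_su\geq P_su(y)-\frac14$ on this ball. Therefore $P_{t+s}u(y)\geq c\delta^n(P_su(y)-\frac14)$. So for a.e.\ $y\in R_n$, all small $t$, and \emph{every} $\psi$,
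\begin{equation}\label{eq:low}
J^\psi(y):=I_{t+s}^\psi(y)-c\delta^n\big(I_s^\psi(y)-\tfrac14\big)\geq0.
\end{equation}

Now decompose $R_{>n}$ by Lemma \ref{lem:charts}, with $k=n+1$ and $\eps=\frac12$. Let $\psi$ equal the corresponding chart on each piece, and let $\psi=0$ elsewhere. By \eqref{eq:stein} and Lemma \ref{lem:clt}, for a.e.\ $y\in R_{>n}$ we have, as $t\to0$,
\begin{align*}
I_s^\psi(y)&\to\det\big(\Id+4L^{-2}\Sigma(y)\big)^{-1/2},\\
I_{t+s}^\psi(y)&\to\det\big(\Id+4L^{-2}(1+\delta^{-2})\Sigma(y)\big)^{-1/2}\leq(L\delta)^{n+1}.
\end{align*}
Fix $L$ so that the first limit is at least $\frac34$. Then fix $\delta$ so that $(L\delta)^{n+1}\leq c\delta^n/4$. With these choices,
\begin{equation}\label{eq:high}
\lim_{t\to0}J^\psi\leq-c\delta^n/4\quad\text{a.e.\ on }R_{>n}.
\end{equation}

Let $f\in\T$, with flow $\Fl_\tau$. A Gaussian is the Fourier transform of a probability measure, so $I_r^\psi$ is an average over $\xi$ of the functions $e^{-i\xi\cdot\psi}P_r(e^{i\xi\cdot\psi})$. Hence \eqref{eq:comm} gives
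\[
\|J^{\psi\circ\Fl_\tau}-J^\psi\circ\Fl_\tau\|_{L^2}\leq C_f|\tau|,
\]
uniformly for small $t$. By \eqref{eq:low}, \eqref{eq:high} and Fatou's lemma,
\[
\m\{y\in R_n:\ \Fl_\tau(y)\notin R_n\}\leq C_f\,\tau^2,
\]
with a larger $C_f$. Dividing $[0,\tau]$ into $k$ equal steps and using the group law improves this bound to $C_f\tau^2/k$, after enlarging $C_f$ once more. So the set is null for every $\tau\in[-1,1]$, and $\one_{R_n}\circ\Fl_\tau=\one_{R_n}$ a.e.

By \eqref{eq:transport}, $\int_{R_n}\dv(v\nabla f)\,d\m=0$ for every Lipschitz $v$ with bounded support. Take $f=M_tg$ with $g$ as in Lemma \ref{lem:irreducible}, so that $|\nabla f|$ and $\Delta f$ are integrable. Letting $v$ increase to $1$ through $1$-Lipschitz cutoffs gives $\int_{R_n}\Delta f\,d\m=0$. We conclude by Lemma \ref{lem:irreducible}.
\end{proof}

From now on, the conditions on $R_{>n}$ in Section 3 hold automatically at every point. We can now show that $\m$ charges every $n$-rectifiable set of positive $\Ha^n$-measure.

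\begin{prop}\label{prop:lusin}
Let $Z\subset X$ be compact and bi-Lipschitz to a subset of $\R^n$. If $\Ha^n(Z)>0$, then $\m(Z)>0$.
\end{prop}

\begin{proof}
Let $\eps$ be small in terms of $n$ and $\eps_n$. We first place part of $Z$ in the good set of a chart.

By Kirchheim's theorem \cite[Lemma 4]{Ki}, there are a norm on $\R^n$, a compact set $E$ with $|E|>0$, and a map $h:E\to Z$ that is $(1+\eps)$-bi-Lipschitz for this norm. Use the coordinates of an Auerbach basis, so that the basis vectors $e_i$ and the coordinate functionals all have norm $1$. There are then $1$-Lipschitz functions $f^i$ on $X$, with bounded support, such that $f^i(h(a))=a_i/(1+\eps)$ for $a\in E$.

The charts $\varphi_t=e^{Kt}M_tf$ converge to $f$ uniformly on $Z$. Hence the differentials of $\varphi_t\circ h$ converge weakly in $L^2(E)$ to $\Id/(1+\eps)$. By Mazur's lemma, some convex combination $\varphi$ of these charts satisfies $|D(\varphi\circ h)-\Id|\leq2\eps$ on a compact set $E'$ of positive measure, which we may take to consist of density points of $E$. Approach a point $a\in E'$ in the direction $e_i$. By \eqref{eq:slope}, we find that
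\[
\tS(h(a))\xi\cdot\xi\geq\max_i\xi_i^2-C\eps|\xi|^2.
\]
Thus $Z'=h(E')$ lies in $\Gd_{C\eps}(\varphi)$, and $|\varphi(Z')|>0$ by the area formula. Shrinking $E'$, we may assume that $Z'$ has diameter less than $r/2$, with $r$ as in Corollary \ref{cor:bilip}.

Choose $x\in Z'$ such that $\varphi(x)$ is a density point of $\varphi(Z')$. Rescale by a large $\lambda$, so that $x$ becomes a $C\eps$-point. In the rescaled space, consider the probability measure $\mu=\int_0^1\nu_s^x\,ds\ll\m$. By Lemma \ref{lem:goodpoint}, there is $M=M(n)$ such that
\[
\mu\big(\Gd_{\eps_n}(\varphi)\cap B(x,M)\big)\geq\tfrac12.
\]
By Lemma \ref{lem:krylov} and the choice of $x$, the part of this set on which $\varphi\notin\varphi(Z')$ has $\mu$-measure tending to $0$ as $\lambda\to\infty$. For large $\lambda$, the remaining part is contained in $Z'$, by Corollary \ref{cor:bilip}. So $\mu(Z')>0$, and hence $\m(Z')>0$.
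\end{proof}

We summarize what the next sections need.

\begin{thm}\label{thm:structure}
The space $X$ has dimension $n$, and the following hold.
\begin{enumerate}
\item Up to a null set, $X$ is a countable union of patches. On each patch, $\Ha^n$ is finite and has the same null sets as $\m$.
\item A Borel set is $\m$-null if and only if it is purely $n$-unrectifiable. In particular, every isometry preserves $\m$-null sets.
\item If $\psi:X\to\R^k$ is Lipschitz and its components have independent gradients a.e.\ on $A$, then $\psi_\#(\m|_A)$ is absolutely continuous.
\end{enumerate}
\end{thm}

\begin{proof}
On a patch, $\m\ll\Ha^n$ by Lemma \ref{lem:krylov}, and $\Ha^n\ll\m$ by Proposition \ref{prop:lusin}. Together with Propositions \ref{prop:patches} and \ref{prop:constant}, this gives (1), the value of the dimension, and the fact that purely $n$-unrectifiable sets are null. The converse in (2) is Proposition \ref{prop:lusin}.

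For (3), work on a patch $(Z,\varphi)$ and write $\psi=F\circ\varphi$ on $Z$, with $F:\R^n\to\R^k$ Lipschitz. Mollifying $F$ and using \eqref{eq:weak}, we get $\nabla\psi=DF(\varphi)\nabla\varphi$ a.e.\ on $Z$. So $DF$ has rank $k$ a.e.\ on $\varphi(A\cap Z)$, and the coarea formula applies.
\end{proof}

\section{The isometry group of a finite-dimensional $RCD(K,\infty)$-space.}

For an isometry $g$ and a measure $\mu$, we abbreviate $g_\#\mu$ to $g\mu$. With Theorem \ref{thm:structure} in hand, fixed point sets can be treated as in \cite{GSR,So}.

\begin{lem}\label{lem:fix}
If $g\in\Iso(X)$ and $g\neq\Id$, then $\m(\Fix(g))=0$.
\end{lem}

\begin{proof}
Suppose not. Let $\mu_0$ be the normalized restriction of $\m$ to a bounded subset of $\Fix(g)$ of positive measure. Let $\mu_1$ be its normalized restriction to a ball $B$ with $gB\cap B=\emptyset$. Let $\pi$ be the optimal geodesic plan from $\mu_0$ to $\mu_1$.

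Take any coupling of $\mu_0$ with $\frac12(\mu_1+g\mu_1)$, and apply $g^{-1}$ to the endpoints lying in $gB$. The result is a coupling of $\mu_0$ with $\mu_1$ of the same cost. Hence $\frac12(\pi+g\pi)$ is optimal. Its marginals are absolutely continuous by Theorem \ref{thm:structure}(2), but it is not induced by a map. This contradicts Theorem \ref{thm:RS}.
\end{proof}

The next two lemmas lead to the local compactness of $\Iso(X)$.

\begin{lem}\label{lem:small}
\begin{enumerate}
\item Let $(Z,\varphi)$ be an $\eps$-patch. If maps $\varphi_j$ with $1$-Lipschitz components converge to $\varphi$ on $Z$, then for each $i$
\[
\limsup_j\int_Z|\nabla\varphi_j^i-\nabla\varphi^i|^2\,d\m\leq\eps\,\m(Z).
\]
\item If isometries $g_j$ converge to the identity uniformly on a compact set $A$, then $\m(A\setminus g_j^{-1}A)\to0$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), the integrand is at most $1-2\Gamma(\varphi_j^i,\varphi^i)+\Sigma^{ii}$. By \eqref{eq:weak}, this converges weakly on $Z$ to $1-\Sigma^{ii}\leq\eps$.

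For (2), let $(Z,\varphi)$ be an $\eps$-patch contained in $A$, with $\eps\leq\eps_n/2$, and apply (1) to $\varphi_j=\varphi\circ g_j$. The Gram matrix of $\varphi_j$ is then at least $(1-\eps_n)\Id$ on $Z$, outside a set of measure at most $C\eps\,\m(Z)+o(1)$, where $C=C(n)$. By \eqref{eq:slope}, this Gram matrix at $y$ is at most $\tS(g_jy)$ for a.e.\ $y$. So $g_jy\in\Gd_{\eps_n}(\varphi)$ for $y\in Z$ outside the exceptional set.

By Corollary \ref{cor:bilip}, $\Ha^n$ is finite on the part of $\Gd_{\eps_n}(\varphi)$ in some neighbourhood of $Z$. The sets $g_jZ$ lie in neighbourhoods that shrink to $Z$, so
\[
\Ha^n\big(g_jZ\cap\Gd_{\eps_n}(\varphi)\setminus Z\big)\to0.
\]
Isometries preserve $\Ha^n$, and $\m\ll\Ha^n$ on $Z$. It follows that $\limsup_j\m(Z\setminus g_j^{-1}Z)\leq C\eps\,\m(Z)$. Now decompose $A$ into disjoint $\eps$-patches, sum, and let $\eps\to0$.
\end{proof}

\begin{lem}\label{lem:count}
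Let $Z$ be a compact set of positive measure, and let $B$ be a ball. There are $N\in\mathbb{N}$ and $\delta>0$ with the following property. If $g_1,\dots,g_N$ are isometries that move each point of $Z$ by at most $\delta$, then the balls $g_iB$ are not pairwise disjoint.
\end{lem}

\begin{proof}
Shrinking $Z$, we may assume that it lies in a patch and that $\m$ and $\Ha^n$ are comparable on it.

Consider the optimal geodesic plan between the normalized restrictions of $\m$ to $Z$ and to $B$. Its marginals have bounded entropy and lie in a bounded set. So, as time tends to $0$, their densities converge weakly in $L^1$ to the initial density. Hence there is $t\in(0,1)$ such that a positive proportion of the geodesics lie in $Z$ at time $t$. Restrict the plan to these geodesics and normalize. We obtain an optimal plan whose marginals $\mu_0$ and $\mu_1$ have bounded densities, such that $\mu_0$ and $\mu_t$ are concentrated on $Z$ and $\mu_1$ is concentrated on $B$.

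Below, $C$ and $c$ denote positive constants independent of $N$ and $\delta$. Fix $N$. Suppose that, for a sequence $\delta\to0$, there are isometries $g_1,\dots,g_N$ as in the statement with the balls $g_iB$ disjoint. All limits refer to this sequence.

By Lemma \ref{lem:small}(2) and the invariance of $\Ha^n$,
\begin{equation}\label{eq:symdiff}
\Ha^n(Z\setminus g_iZ)=\Ha^n(g_iZ\setminus Z)\to0.
\end{equation}
Let $\alpha$ be the normalized restriction of $\mu_0$ to $\bigcap_ig_iZ$, and put $\beta=\frac1N\sum_ig_i\mu_1$. Split an optimal coupling of $\alpha$ and $\beta$ into $N$ parts, according to the ball $g_iB$ that contains the endpoint. This gives probability measures $\alpha_i$ on $Z$ with $\alpha=\frac1N\sum_ig_i\alpha_i$. They satisfy $\alpha_i\leq CN\Ha^n|_Z\leq CN\m$.

Let $\pi_i$ be the optimal geodesic plan from $\alpha_i$ to $\mu_1$, and let $\lambda_i$ be its marginal at time $t$. Then $\frac1N\sum_ig_i\pi_i$ is an optimal geodesic plan from $\alpha$ to $\beta$. By convexity of the entropy,
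\begin{equation}\label{eq:ent}
\Ent(\lambda_i)\leq(1-t)\log N+C.
\end{equation}
The measures $g_i\lambda_i$ and $\beta$ are absolutely continuous, by Theorem \ref{thm:structure}(2). So the restriction of $\frac1N\sum_ig_i\pi_i$ to $[t,1]$ is induced by a map, by Theorem \ref{thm:RS}. Since the balls $g_iB$ are disjoint, the measures $g_i\lambda_i$ are mutually singular.

We claim that $\lambda_i(Z)\to1$. The measures $\alpha$, $\frac1N\sum_i\alpha_i$ and $\frac1N\sum_ig_i\mu_0$ all converge to $\mu_0$ in $W_2$. Moreover $W_2(\frac1N\sum_ig_i\mu_0,\beta)\leq W_2(\mu_0,\mu_1)$. Therefore the plan $\frac1N\sum_i\pi_i$, whose cost is $W_2(\alpha,\beta)^2$, has cost at most $W_2(\mu_0,\mu_1)^2+o(1)$. The measures $\bar\lambda=\frac1N\sum_i\lambda_i$ live on a fixed bounded set, and by \eqref{eq:ent} their densities are weakly precompact in $L^1$. Every limit has finite entropy and is a $t$-intermediate point between $\mu_0$ and $\mu_1$. So it equals $\mu_t$, by Theorem \ref{thm:RS}. Thus $\bar\lambda(Z)\to\mu_t(Z)=1$, which proves the claim.

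We can therefore choose Borel sets $E_i\subset Z$ such that $\lambda_i(E_i)\to1$ and the sets $g_iE_i$ are disjoint. Jensen's inequality on $E_i$ and on its complement gives
\[
\Ent(\lambda_i)\geq-\lambda_i(E_i)\log\m(E_i)-C.
\]
By \eqref{eq:ent}, $\liminf\m(E_i)\geq cN^{t-1}$. Using \eqref{eq:symdiff}, we conclude that
\[
cN^t\leq\liminf\sum_i\Ha^n(g_iE_i)\leq\limsup\Ha^n\Big(\bigcup_ig_iZ\Big)=\Ha^n(Z).
\]
This is impossible when $N$ is large.
\end{proof}

\begin{prop}\label{prop:lc}
The group $\Iso(X)$ is locally compact.
\end{prop}

\begin{proof}
Fix a compact set $A$ of positive measure. By Lemma \ref{lem:small}(2), there is a symmetric neighbourhood $V$ of the identity such that $\m(A\cap g^{-1}A)\geq\m(A)/2$ for all $g\in V$.

Let $(g_j)$ be a sequence in $V$. After passing to a subsequence, the compact sets
\[
\{(y,g_jy):\ y\in A\cap g_j^{-1}A\}\subset A\times A
\]
converge in the Hausdorff distance. Let $Z$ be the projection of the limit to the first factor. Then $\m(Z)\geq\m(A)/2$, and $g_j$ converges uniformly on $Z$.

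We claim that $(g_jy)$ is totally bounded for every $y\in X$. Otherwise there is a ball $B$ around $y$ such that infinitely many of the balls $g_jB$ are pairwise disjoint. For large $j$ and $k$, the isometry $g_k^{-1}g_j$ moves the points of $Z$ by an arbitrarily small amount. Fixing a large $k$ and varying $j$ contradicts Lemma \ref{lem:count}.

By a diagonal argument, a subsequence of $(g_j)$ converges pointwise. The same reasoning applies to the inverses, so the limit is a surjective isometry. Hence $V$ is relatively compact.
\end{proof}

\begin{lem}\label{lem:orbit}
Let $L$ be a closed subgroup of $\Iso(X)$, and let $0\leq k\leq n$. Let $\psi:X\to\R^k$ be an $L$-invariant Lipschitz map whose components have independent gradients on a Borel set $A$. Then for a.e.\ $x\in A$ there is a set $L'\subset L$ of full Haar measure such that $L'x$ has $\sigma$-finite $\Ha^{n-k}$-measure.
\end{lem}

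\begin{proof}
Let $S$ be a countable union of patches that has full measure. By the coarea inequality, $S\cap\psi^{-1}(a)$ has $\sigma$-finite $\Ha^{n-k}$-measure for a.e.\ $a\in\R^k$. By Theorem \ref{thm:structure}(3), this holds with $a=\psi(x)$ for a.e.\ $x\in A$. By Theorem \ref{thm:structure}(2) and Fubini's theorem, for a.e.\ $x$ the set $L'=\{\ell\in L:\ell x\in S\}$ has full Haar measure. Finally, $L'x\subset S\cap\psi^{-1}(\psi(x))$.
\end{proof}

We can now prove the first theorem.

\liegroup*

\begin{proof}
Fix an $\eps$-patch $(Z,\varphi)$ of positive measure, with $\eps$ small in terms of $n$. By Proposition \ref{prop:lc}, Theorem \ref{thm:GY} applies to $\Iso(X)$. Let $G'$ and $H$ be as in that theorem, and average the chart over $H$:
\[
\psi=\int_H\varphi\circ h\,dh.
\]
This map is $H$-invariant and has $1$-Lipschitz components. It converges to $\varphi$ on $Z$ as $H$ shrinks to the identity. By Lemma \ref{lem:small}(1), we may choose $H$ so small that the components of $\psi$ have independent gradients on a set $A\subset Z$ of positive measure.

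Apply Lemma \ref{lem:orbit} with $k=n$. For a.e.\ $x\in A$, countably many cosets of the isotropy group $H_x$ cover almost all of $H$. So $H_x$ has positive Haar measure and is therefore open. A compact metrizable group has only countably many open subgroups, so one of them fixes a set of positive measure pointwise. By Lemma \ref{lem:fix}, this subgroup is trivial. Hence $H$ is finite, and $G'$ is locally isomorphic to the Lie group $G'/H$. Since $G'$ is open, $\Iso(X)$ is a Lie group.
\end{proof}

\begin{rem}\label{rem:limits}
Let $X$ be a pointed measured Gromov limit of $RCD(K,\infty)$-spaces of dimension at most $n$, for example of weighted $n$-manifolds with $\mathrm{Ric}+\Hess V\geq K$. By \cite{GMS}, $X$ is an $RCD(K,\infty)$-space, and any $n+1$ functions in $W^{1,2}(X)$ are strong $W^{1,2}$-limits of functions on the approximating spaces. By \cite{AH}, the Gram matrices then converge strongly, so the limiting Gram determinant vanishes. Thus $\m(R_{>n})=0$, and $X$ has dimension at most $n$. In particular $\Iso(X)$ is a Lie group.
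\end{rem}

\section{Bounding the dimension of the isometry group.}

As in \cite{GSR}, we pass to isotropy groups one point at a time. First we bound the dimension of orbits.

\begin{lem}\label{lem:orbitdim}
In the situation of Lemma \ref{lem:orbit}, $\dim L-\dim L_x\leq n-k$ for a.e.\ $x\in A$.
\end{lem}

\begin{proof}
For $f$ Lipschitz on $X$ and $\eta\in C_c^\infty(L)$, put
\[
f_\eta(y)=\int_L\eta(h)f(h^{-1}y)\,dh,
\]
using a left Haar measure. The function $f_\eta$ is Lipschitz, and $f_\eta(\ell y)=f_{\eta(\ell\,\cdot)}(y)$. In particular $\ell\mapsto f_\eta(\ell x)$ is smooth.

Suppose that a vector $v$ in the Lie algebra of $L$ is annihilated by the differentials at the identity of all these functions. By the translation formula, each $f_\eta$ is constant along $\exp(tv)x$. Hence so is each $f$, and $\exp(tv)\in L_x$.

Put $q=\dim L-\dim L_x$. By the previous paragraph, there is a Lipschitz map $\Psi:X\to\R^q$ such that $\ell\mapsto\Psi(\ell x)$ is a submersion near the identity. If $L'$ has full Haar measure, then $\Psi(L'x)$ is not Lebesgue null, so $\Ha^q(L'x)>0$. Lemma \ref{lem:orbit} now gives $q\leq n-k$.
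\end{proof}

\begin{prop}\label{prop:chain}
Let $L$ be a closed subgroup of $\Iso(X)$, and let $0\leq k\leq n$. Suppose that $L$ preserves $k$ Lipschitz functions whose gradients are independent on a set $A$ of positive measure. Then
\[
\dim L\leq\frac{(n-k)(n-k+1)}2.
\]
\end{prop}

\begin{proof}
We use downward induction on $k$. After removing a null set from $A$, the conclusion of Lemma \ref{lem:orbitdim} holds at every point of $A$. If $k=n$, the identity component of $L$ fixes $A$ pointwise, so it is trivial by Lemma \ref{lem:fix}.

Let $k<n$, and let $\mathcal V$ be the span of the $k$ given gradients. We claim that for some $p\in A$, the gradient of $d(p,\cdot)$ lies outside $\mathcal V$ on a subset of $A$ of positive measure. Suppose not. On $A$, every $1$-Lipschitz function $f$ is a pointwise limit of finite minima of functions $f(p)+d(p,\cdot)$ with $p\in A$. By locality and \eqref{eq:weak}, $\nabla f\in\mathcal V$ a.e.\ on $A$. This contradicts the fact that $R_n$ has full measure.

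The isotropy group $L_p$ preserves $d(p,\cdot)$ as well as the given functions. By induction,
\[
\dim L\leq(n-k)+\dim L_p\leq(n-k)+\frac{(n-k-1)(n-k)}2.\qedhere
\]
\end{proof}

\dimensionbound*

\begin{proof}
Apply Proposition \ref{prop:chain} with $L=\Iso(X)$, $k=0$ and $A=X$.
\end{proof}

\section{Spaces whose isometry group has maximal dimension.}

In this section $L$ is the identity component of $\Iso(X)$, and we assume that $\dim L=n(n+1)/2$. We do not know in advance that $L$ acts properly, so we first work on a single orbit.

\begin{lem}\label{lem:model}
There is a dense orbit $O=L/L_p$ carrying an $L$-invariant Riemannian metric for which it is homothetic to $\R^n$, $\mathbb{S}^n$, $\R P^n$ or $\mathbb{H}^n$. Moreover, $L$ is the identity component of the isometry group of this metric.
\end{lem}

\begin{proof}
By Proposition \ref{prop:chain} with $k=1$, every $L$-invariant Lipschitz function has zero gradient, and so is constant by \eqref{eq:stl}. Applying this to the distance from an orbit shows that every orbit is dense. By Lemma \ref{lem:orbitdim}, there is $p$ such that the connected manifold $O=L/L_p$ has dimension at most $n$. We identify $O$ with $Lp$ as a set. The action of $L$ on $O$ is effective, since $O$ is dense.

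Let $d'(x,y)$ be the infimum of the $d$-diameters of paths from $x$ to $y$ in the manifold $O$. This is an $L$-invariant metric. It induces the manifold topology: $d$ is continuous on $O$, and a path that leaves a small coordinate ball around $x$ meets its compact boundary, which is at positive $d$-distance from $x$.

The isometry group of the connected, locally compact space $(O,d')$ is locally compact and has compact isotropy groups, by the theorem of van Dantzig and van der Waerden. It acts transitively on a manifold, so it is a Lie group by \cite{MZ}. Hence $O$ carries a Riemannian metric invariant under this group, and $L$ injects continuously into the isometry group of that metric. By \cite[Theorem II.3.1]{Ko}, the isometry group of a connected Riemannian $q$-manifold has dimension at most $q(q+1)/2$, with equality only for the four listed spaces. The lemma follows.
\end{proof}

It remains to compare the Riemannian distance with $d$.

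\maximal*

\begin{proof}
Let $O$ be as in Lemma \ref{lem:model}, and let $\rho$ be its Riemannian distance. The group $L$ is transitive on unordered pairs of points at a given $\rho$-distance. So $d=\omega\circ\rho$ on $O$, where $\omega$ is continuous, subadditive, and positive away from $0$.

We claim that $d(x_j,y_j)\to0$ implies $\rho(x_j,y_j)\to0$ for points of $O$. This is clear if $O$ is compact.

Suppose that $O$ is $\R^n$ or $\mathbb{H}^n$ with $n\geq2$, and let $r\geq1$. Two points at $\rho$-distance $1$ are both at $\rho$-distance $r$ from some third point. Hence $\omega(r)\geq\omega(1)/2$, and the claim follows.

If $O=\R$, then $L=\R$ acts by translations. An element $\ell$ moves every point of $O$, and hence of $X$, by the same amount $\omega(|\ell|)$. Since $L$ has the topology of pointwise convergence on $X$, $\omega(|\ell|)\to0$ forces $\ell\to0$. This proves the claim in all cases.

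By the claim, $(O,d)$ is complete. Therefore $O=X$, and $d$ and $\rho$ induce the same topology. By subadditivity, $c=\lim_{r\to0}\omega(r)/r$ exists in $(0,\infty]$. The $d$-length of every nonconstant curve is $c$ times its $\rho$-length. Both $d$ and $\rho$ are length metrics, so $c<\infty$ and $d=c\rho$.
\end{proof}

\end{document}
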